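\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathbb O}
\def\Hom{{\rm Hom}} \def\Irr{{\rm Irr}} \def\ind{{\rm ind}} \def\tr{{\rm tr}}
\def\SL{{\rm SL}} \def\GL{{\rm GL}} \def\PGL{{\rm PGL}} \def\SU{{\rm SU}}
\def\SO{{\rm SO}} \def\Sp{{\rm Sp}} \def\Spin{{\rm Spin}} \def\PGSp{{\rm PGSp}}

\title[Howe duality and its failure]{Howe duality and its failure\\ for the dual pair $G_2\times F_4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gan and Savin proved Howe duality for three $p$-adic dual pairs $G_2\times{\rm Aut}(J)$. We treat the largest pair of the series, $G_2\times F_4\subset E_8$. Every irreducible representation of $G_2$ has a nonzero theta lift of finite length, and Howe duality holds outside two explicit thin families. It is false in general: infinitely many supercuspidal representations lift to a direct sum of two irreducible representations. We also give a short local proof that the hypothesis $p\ne3$ in the theorem of Gan and Savin can be dropped.
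\end{abstract}

\maketitle

\section{\bf Introduction}

Fix a finite extension $F$ of $\mathbb Q_p$. A Freudenthal--Jordan algebra $J$ of degree $3$ gives rise to a dual pair $G_2\times{\rm Aut}(J)$. Gan and Savin \cite{GS} established Howe duality when ${\rm Aut}(J)$ is $PD^\times$, $\PGL_3\rtimes\mathbb Z/2\mathbb Z$ or $\PGSp_6$. The series ends with the $27$-dimensional algebra $J$ and the pair of split groups
\[ G\times H=G_2\times F_4\subset E_8, \]
which is our subject. Let $\Pi$ be the minimal representation of $E_8$. For $\pi\in\Irr(G)$, write the maximal $\pi$-isotypic quotient of $\Pi$ as $\pi\otimes\Theta(\pi)$, and let $\theta(\pi)$ be the cosocle of $\Theta(\pi)$. Define $\Theta(\tau)$ for $\tau\in\Irr(H)$ likewise. Howe duality is the assertion that each nonzero big theta lift has finite length and a unique irreducible quotient.

Two thin families play a special role. We call $\pi\in\Irr(G)$
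\begin{itemize}
\item \emph{distinguished} if it has a nonzero $\SU_3^K$-invariant functional for some \'etale quadratic algebra $K$, where $\SU_3^{F\times F}=\SL_3$;
\item \emph{critical} if it is a non-tempered subquotient of $I_P(3/2,\sigma)={\rm Ind}_P^G(|\det|^{3/2}\sigma)$ for some $\sigma\in\Irr(\PGL_2)$, where $P$ is the Heisenberg parabolic subgroup.
\end{itemize}
Distinguished representations are nongeneric, and they occur in the correspondence with $\widetilde{\SL}_2$ studied in \cite{GG}. Our first result extends the theorem of Gan and Savin to $F_4$.

\begin{thm}\label{T:1}
Let $\pi\in\Irr(G_2)$.

(i) The lift $\Theta(\pi)$ to $F_4$ is nonzero and has finite length. It is semisimple if $\pi$ is supercuspidal.

(ii) If $\pi$ is neither distinguished nor critical, then $\theta(\pi)$ is irreducible. For two such representations,
\[ \theta(\pi_1)\cong\theta(\pi_2)\Longrightarrow\pi_1\cong\pi_2. \]
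\end{thm}

One would like to remove the hypothesis in (ii). This is impossible.

\begin{thm}\label{T:2}
Howe duality for $G_2\times F_4$ is false over every $F$. More precisely, let $\pi\in\Irr(G_2)$ be supercuspidal and distinguished.

(i) Either $\Theta(\pi)$ is decomposable, or it is an irreducible representation $\tau$ and $\Theta(\tau)$ is decomposable.

(ii) If $\Hom_{\SL_3}(\pi,\C)=0$, then $\Theta(\pi)$ is the direct sum of two inequivalent irreducible representations. There are infinitely many such $\pi$.
\end{thm}

We do not determine $\theta(\pi)$ for critical $\pi$, or for distinguished $\pi$ that are not supercuspidal. Nor do we prove that $\Theta(\tau)$ always has finite length.

Our last result concerns a hypothesis in \cite[Thm.~1.2(i)]{GS}.

\begin{thm}\label{T:3}
Let $D$ be a cubic division algebra over $F$. For all $p$, every irreducible representation of $PD^\times$ has a nonzero theta lift to $G_2$.
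\end{thm}

For $p\neq3$ this was deduced in \cite{GS} from \cite{LT}. The case $p=3$ is contained in recent work of Takanashi \cite{T}, which uses the stable twisted trace formula and assumes the twisted weighted fundamental lemma. What is new here is an unconditional proof by elementary counting.

Earlier work on $G_2\times F_4$ includes results on spherical representations \cite{MS,SW} and on global lifts \cite{GRS}. Loke \cite{Lo} studied the real pair with $G_2$ compact, where, as we recall, reducible lifts also occur. The closest recent papers treat other pairs. Karasiewicz and Savin \cite{KS} handle $\PGL_2\times F_4$, where Howe duality has one isolated failure. Baki\'c, Gan and Savin \cite{BGS} handle $\SL_3\times E_6\subset E_8$ for generic unitarizable representations of $\SL_3$.

Our method is the period ping-pong of \cite{GS}. It requires the lift $R(E)$ of the trivial representation for a dual pair $\Spin_8^E\times\Spin_8^E$ in $E_8$, where $E$ is an \'etale cubic algebra. For the pairs of \cite{GS}, the analogous lift lies in a single degenerate principal series. In \S\ref{S:seesaw} we find that $R(E)$ has an extra constituent for each factor $F$ of $E$. These constituents detect the distinguished representations and cause the failure. The periods needed for generic representations are computed in \S\ref{S:shalika}, and the three theorems are proved in \S\S\ref{S:howe}--\ref{S:D}. Numbered references to \cite{GS} follow its arXiv version of February 2021.

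\section{\bf Preliminaries}

We write $\ind$ for unnormalized compact induction, and Jacquet modules are unnormalized. We use freely the principle of \cite[\S6]{BZ}: for an algebraic action, there is no nonzero equivariant distribution if no orbit carries one.

\subsection{\bf The groups.}
Let $\OO$ be the split octonion algebra, so that $G={\rm Aut}(\OO)$. Let $\alpha$ (short) and $\beta$ (long) be the simple roots. The maximal parabolic subgroups are $P=MN$ and $Q=LU$, with $U_\alpha\subset M$ and $U_\beta\subset L$. Put $V=U_\alpha N$. Let $\psi_\alpha,\psi_\beta$ be nontrivial characters of $V$ supported on $U_\alpha,U_\beta$, and put $\psi_V=\psi_\alpha\psi_\beta$. Generic characters $\psi_E$ of $N$ are indexed by \'etale cubic algebras $E$.

The algebra $J=H_3(\OO)$ has norm $N_J$, adjoint $y^\#$ and traceless part $J_0$. The group $H={\rm Aut}(J)$ has standard maximal parabolic subgroups $Q_j=L_jU_j$, in Bourbaki's numbering. Thus $Q_1$ is the Heisenberg parabolic subgroup, with $L_1={\rm GSp}_6$. The group $Q_4$ stabilizes the line through a rank one element of $J_0$, and $[L_4,L_4]=\Spin_7$.

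There is an embedding $E\to J$ whose stabilizer $H_E$ is the quasi-split group $\Spin_8^E$. All embeddings are conjugate, since $H^1(F,H_E)=1$. The centralizer $G_E\supset G$ of $H_E$ in $E_8$ is a second copy of $\Spin_8^E$.

\subsection{\bf The minimal representation.}
The representation $\Pi$ is unitarizable and spherical. Let $\mathcal P=\mathcal M\mathcal N\supset P$ be the Heisenberg parabolic subgroup of $E_8$, and let $\nu$ be the character by which $\mathcal M$ acts on the center $Z$ of $\mathcal N$. For $\psi\neq1$, the module $\Pi_{Z,\psi}$ is the irreducible Heisenberg representation of $\mathcal N$ \cite{GS05}.

The characters of $\mathcal N$ form the space $F\oplus J\oplus J\oplus F$. Let $\Omega$ be the orbit of highest weight vectors in it. By \cite[Thm.~6.1]{MS} there is an exact sequence
\begin{equation}\label{E:MS}
0\to C_c^\infty(\Omega)\to\Pi_Z\to\Pi_{E_7}\otimes|\nu|^3\ \oplus\ |\nu|^5\to0 .
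\end{equation}
Here $\mathcal N$ acts at $x\in\Omega$ by the character $x$, and $(mf)(x)=|\nu(m)|^5f(m^{-1}x)$. The center of $\mathcal M$ acts trivially on the minimal representation $\Pi_{E_7}$. The points of $\Omega$ with first coordinate $1$ are the $(1,y,y^\#,N_J(y))$, and a point $(0,y,z,d)\in\Omega$ satisfies $y^\#=0$. A consequence is \cite[p.~213, Lemma 2.9]{GrS}:
\begin{equation}\label{E:NE}
\Pi_{N,\psi_E}\cong C_c^\infty(H/H_E).
\end{equation}

\begin{lemma}\label{L:embed}
Let $\mathcal P_1$ be the maximal parabolic subgroup of $E_8$ of type $D_7$, with fundamental weight $\omega_1$. Then $\Pi$ embeds in $\ind_{\mathcal P}^{E_8}|\nu|^5$ and in $\ind_{\mathcal P_1}^{E_8}|\omega_1|^3$.
\end{lemma}

\begin{proof}
The first embedding comes from \eqref{E:MS}. The Heisenberg Jacquet module of $\Pi_{E_7}$ has the quotient $|\nu'|^3$, where $\nu'$ is the highest root of $E_7$ \cite[Thm.~6.1]{MS}. Since $\nu\nu'=\omega_1$, we get $\Pi\subset\ind_{\mathcal P\cap\mathcal P_1}^{E_8}|\omega_1|^3$. The spherical function, which generates $\Pi$, lies in $\ind_{\mathcal P_1}^{E_8}|\omega_1|^3$.
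\end{proof}

We need two more results from the literature.

\vskip 5pt
\noindent(A) \cite[Thm.~7.6]{MS} The kernel of $\Pi_N\to\Pi_{\mathcal N}$ has a filtration whose two pieces are, up to twists,
\[ \ind_{M\times Q_3}^{M\times H}C_c^\infty(\GL_2)\quad\text{and}\quad\ind_{B\times Q_4}^{M\times H}C_c^\infty(\GL_1). \]
Here $B\subset M$ is a Borel subgroup, and $Q_3,Q_4$ act through their quotients $\GL_2,\GL_1$.

\vskip 5pt
\noindent(B) \cite{KS} For $\PGL_2\times H\subset E_7$, the big theta lift of an irreducible representation of $\PGL_2$ has finite length. Its cuspidal support lies on a Levi subgroup of semisimple rank at most $1$. Every irreducible quotient of $C_c^\infty(H/\Spin_9)$ is a quotient of such a lift.

\subsection{\bf Contragredients and periods.}

\begin{lemma}\label{L:dual}
If $\tau$ is an irreducible representation of $G$ or $H$, then $\tau^\vee\cong\tau$ or $\tau^\vee\cong\bar\tau$.
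\end{lemma}

\begin{proof}
Tempered representations are unitarizable. So let $\tau$ be the Langlands quotient attached to a representation $\sigma$ of a proper Levi subgroup $M_0$. Let $w$ represent $-1$ in the Weyl group. Then $\tau^\vee$ is the Langlands quotient attached to $w\sigma^\vee$. To prove $w\sigma^\vee\cong\sigma$, it suffices by character theory to show that every maximal torus $T\subset M_0$ is inverted by an element of $M_0(F)w$.

The adjoint group of $M_0$ is a product of groups $\PGL_n$, $\SO_{2n+1}$ and $\PGSp_{2n}$. In each of them, every maximal torus is inverted by an $F$-automorphism. Indeed, the torus comes from an \'etale algebra; use transpose inverse for its trace form in the first case, and the involution of the algebra in the other two. Such an automorphism differs from ${\rm Ad}(w)$ by a rational point of the adjoint group. This point lifts to $M_0(F)$, because the center of $M_0$ is a split torus. Finally, $w$ inverts that center.
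\end{proof}

For $\pi\in\Irr(G)$ and $\tau\in\Irr(H)$ put
\begin{gather*}
d_E(\pi)=\dim\Hom_N(\pi,\psi_E),\qquad s_K(\pi)=\dim\Hom_{\SU_3^K}(\pi,\C),\\
e_E(\tau)=\dim\Hom_{H_E}(\tau,\C).
\end{gather*}
Since $\bar\psi_E$ is conjugate to $\psi_E$, Lemma \ref{L:dual} shows that these numbers are unchanged by taking contragredients. Set
\[ b_E(\pi)=\begin{cases}0&\text{if $E$ is a field,}\\ s_K(\pi)&\text{if $E=F\times K$ with $K$ a field,}\\ 3s_{F\times F}(\pi)&\text{if $E=F^3$.}\end{cases} \]
The numbers $s_K(\pi)$ are finite, because $G/\SU_3^K$ is a wavefront spherical variety \cite[Thm.~5.1.5]{SV}. If $\pi$ is nontrivial, then $d_E(\pi)\ne0$ for some $E$. If $\pi$ is nongeneric, then all $d_E(\pi)$ are finite. (See \cite[Lemma 3.4]{GS}, and Prop.~3.4 of the published version.)

\begin{lemma}\label{L:nongen}
A distinguished representation is nongeneric.
\end{lemma}

\begin{proof}
Otherwise $C_c^\infty(G/\SU_3^K)$ has a Whittaker functional. Then $\psi_V$ is trivial on the intersection of $V$ with some conjugate of $\SU_3^K$. So the orthogonal complement of the Lie algebra of this conjugate meets $f+\mathfrak b$, where $\mathfrak b\supset{\rm Lie}(V)$ is a Borel subalgebra and $f$ is an opposite regular nilpotent element. By Kostant, $f+\mathfrak b$ consists of regular elements. But over $\bar F$ the complement is the $\mathfrak{sl}_3$-module $3\oplus3^*$, whose elements have centralizers of dimension at least $3$.
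\end{proof}

\section{\bf The See-Saw Argument}\label{S:seesaw}

Let $R(E)=\Pi_{H_E}$, a representation of $G_E$. The see-saw identity reads
\begin{equation}\label{E:seesaw}
\Hom_{H_E}(\Theta(\pi),\C)\cong\Hom_G(R(E),\pi).
\end{equation}

\subsection{\bf The structure of $R(E)$.}
Let $P_E=M_EN_E$ be the Heisenberg parabolic subgroup of $G_E$, with $M_E=\{m\in\GL_2(E):\det m\in F^\times\}$. Let $\mathcal I$ be the set of factors $F$ of $E$, so that $|\mathcal I|$ is $0$, $1$ or $3$. Each $i\in\mathcal I$ gives an $8$-dimensional orthogonal representation of $G_E$ over $F$. Let $P_i$ be the stabilizer of an isotropic line in it.

For a standard parabolic subgroup $P'$ put $\mathcal D(P')=\ind_{P'}^{G_E}\delta_{P'}$. As $-1$ lies in the Weyl group, $\mathcal D(P')$ has the same constituents as $C^\infty(P'\backslash G_E)$. These are the pairwise inequivalent generalized Steinberg representations $v(P'')$ with $P''\supset P'$, each occurring once \cite[Ch.~X, \S4]{BW}. If $P'$ is maximal, the only proper nonzero submodule of $\mathcal D(P')$ is $v(P')$, the kernel of integration.

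\begin{thm}\label{T:R}
The module $R(E)$ surjects onto $\mathcal D(P_E)$. The kernel has a finite filtration whose pieces are the $v(P_i)$ for $i\in\mathcal I$, each occurring exactly once, and modules with trivial action of $G_E$.
\end{thm}

\begin{proof}
\emph{Step 1: quotients of $R(E)$.} Restrict the functions in Lemma \ref{L:embed} to $G_E$. We have $\mathcal P\cap G_E=P_E$, $H_E\subset[\mathcal M,\mathcal M]$ and $|\nu|^5=\delta_{P_E}$. This gives a map $R(E)\to\mathcal D(P_E)$.

The group $P_i$ is defined by a cocharacter $\mu_i$ which is a sum of two orthogonal coroots. It acts with weight $2$ on the $6$-dimensional unipotent radical. All cocharacters of $E_8$ of squared length $4$ are conjugate, so $\mu_i$ defines a conjugate of $\mathcal P_1$. The derived group of its Levi factor contains $H_E$, and
\[ |\omega_1(\mu_i(t))|^3=|t|^{12}=\delta_{P_i}(\mu_i(t)). \]
This gives a map $R(E)\to\mathcal D(P_i)$. All these maps are onto, since the spherical vector goes to a positive function.

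\vskip 5pt
\emph{Step 2: an upper bound.} Let $M'N'$ be the Heisenberg parabolic subgroup of $H_E$, so that $M'\cong M_E$. Then $R(E)$ is a quotient of $(\Pi_{N'})_{M'}$. Apply \eqref{E:MS} to the conjugate of $\mathcal P$ defined by the highest coroot of $H_E$. The right hand term has no $M'$-coinvariants, by its central characters. So $R(E)$ is a quotient of $(C_c^\infty(\Omega')\otimes|\nu|^5)_{M'}$, where $\Omega'\subset\Omega$ is the set of characters trivial on $N'$.

Over $\bar F$, a point $x\in\Omega'$ is a triple of linear maps $x_j:\bar F^2\to8_j$, where $8_1,8_2,8_3$ are the $8$-dimensional representations of $G_E$. The group $M'$ acts on the sources. Let $X_j$ be the image of $x_j$. In the coordinates above, $x=(0,y,z,0)$ with $y,z$ off-diagonal, and $\SL_2^3\subset M'$ moves any triple $(y_j)\in\prod X_j$ into the position of $y$. The equation $y^\#=0$ therefore says that each $X_j$ is isotropic and that $X_jX_k=0$ for $j\ne k$.

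Consider first the closed set where all $\dim X_j\le1$. The stabilizer in $M'$ of such a point has modulus character $|\nu|^{\pm r}$ with $r\le3$, and $|\nu|$ is nontrivial on it. Since $5>3$, this set contributes no coinvariants.

Now suppose that some $X_j$ is a plane. Its stabilizer is a Heisenberg parabolic subgroup of $G_E$. For $k\neq j$, its annihilator in $8_k$ is the plane fixed by the same subgroup. Hence this subgroup is independent of the choice of $j$, and so is defined over $F$. If it equals $P_E$, then $x$ takes values in the three fixed planes and is given by a matrix $g\in M_2(E)$ with $\det g\neq0$.

Moreover, $\langle Xx,x\rangle=0$ for all $X\in\mathfrak e_7$, where $\langle\ ,\ \rangle$ is the symplectic form, because $x$ is a highest weight vector. Take for $X$ the lowest root vector of $G_E$, which maps each fixed plane isomorphically onto the opposite one. The equation becomes $\tr_{E/F}(c\det g)=0$ for a constant $c\in E^\times$. Put
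\[ Y=\{g\in M_2(E):\ \det g\ne0,\ \tr_{E/F}(c\det g)=0\}, \]
with $(m,m')\in M_E\times M'$ acting by $g\mapsto mgm'^{-1}$. We have shown that $R(E)$ is a quotient of
\[ \ind_{P_E}^{G_E}W,\qquad W=(C_c^\infty(Y)\otimes|\nu|^5)_{M'}. \]

We compute $W$ stratum by stratum. On the open set where $\det g\in E^\times$, the group $M'$ acts freely, and $m^{-1}g=g\,(g^{-1}mg)^{-1}$ with $g^{-1}mg\in M'$. So $M_E$ acts on the coinvariants by the character $|\det|^5=\delta_{P_E}$.

The complement is a disjoint union of sets $Y_i=\{\det g_i=0\}$ for $i\in\mathcal I$. On $Y_i$, the remaining components of $g$ are invertible and form a single $M'$-orbit, with stabilizer the $i$-th factor $\SL_2(F)$. The locus $g_i=0$ contributes $\delta_{P_E}$. On the rank one locus write $g_i=v\otimes u$. Taking coinvariants means integrating over $u\in F^2$, which produces functions of $v$ that are homogeneous of degree $-2$. These are the densities on $\mathbb P^1$, twisted by $\delta_{P_E}$. Their constituents are $\delta_{P_E}$ and ${\rm st}_i\otimes\delta_{P_E}$, where ${\rm st}_i$ is the Steinberg representation of the $i$-th factor.

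Thus $R(E)$ has a finite filtration in which each piece is a quotient either of a direct sum of copies of $\mathcal D(P_E)$, or of
\[ A_i=\ind_{P_E}^{G_E}({\rm st}_i\otimes\delta_{P_E}). \]
Each $A_i$ is used once. Its constituents are those of $\mathcal D(P_E\cap P_i)$ that are not in $\mathcal D(P_E)$, namely $v(P_i)$ and $v(P_E\cap P_i)$.

\vskip 5pt
\emph{Step 3: a Fourier coefficient.} Let $\psi_0$ be the generic character $(1,0,0,1)\in F\oplus E\oplus E\oplus F$ of $N_E$. By \eqref{E:MS}, $\Pi_{N_E,\psi_0}$ is the space of compactly supported functions on
\[ \{y\in E^\perp\subset J:\ y^\#\in E^\perp,\ N_J(y)=1\}. \]
Over $\bar F$ this is the set of triples of isotropic octonions with $\tr(y_1y_2y_3)=1$.

We claim that it is one $\Spin_8$-orbit, with stabilizer $\SL_3$. The stabilizer of $y_1$ is $\SL(A)\ltimes\wedge^2A$ with $\dim A=4$. Write $y_2=(a,a^*)$ and $y_3=(b^*,b)$, where $a,b\in A$ and $a^*,b^*\in A^*$, and the first entries lie in the submodules. The equations are $a^*(a)=b^*(b)=0$ and $a^*(b)=1$. Now $\SL(A)$ is transitive on the pairs $(a^*,b)$, with stabilizer $\SL_3$, and $\wedge^2A$ is simply transitive on the possible $(a,b^*)$. This proves the claim.

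Simply connected $p$-adic groups have trivial $H^1$, so there is at most one $H_E(F)$-orbit. Hence $\dim R(E)_{N_E,\psi_0}\le1$.

The open Bruhat cell shows that $\mathcal D(P_E)$ and $A_i$ have nonzero $\psi_0$-coinvariants. The representation $v(P_i)$ has none, by \cite{MW,Va}: its Gelfand--Kirillov dimension is at most $6$, while the nilpotent orbit of $\psi_0$ has dimension $18$. So $v(P_E)$ and $v(P_E\cap P_i)$ have nonzero $\psi_0$-coinvariants, whereas the kernel of $R(E)\to\mathcal D(P_E)$ has none. By Step 2, this kernel is built from trivial modules and at most one copy of each $v(P_i)$. By Step 1, each $v(P_i)$ does occur.
\end{proof}

\subsection{\bf Restriction to $G_2$.}

\begin{cor}\label{C:R}
If $\pi\in\Irr(G)$ is not critical, then
\[ \dim\Hom_{H_E}(\Theta(\pi),\C)\le d_E(\pi)+b_E(\pi). \]
Equality holds if $\pi$ is supercuspidal.
\end{cor}

\begin{proof}
We use \eqref{E:seesaw} and Theorem \ref{T:R}. The trivial representation is critical, so the trivial pieces do not contribute.

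By \cite[Prop.~5.4]{GS} with $s=5/2$, the $G$-module $\mathcal D(P_E)$ contains $\ind_N^G\bar\psi_E$. The quotient is built from $I_P(7/2,1)$, $I_Q(7/2,1)$, and modules $I_P(3/2,\Sigma)$ with $\Sigma$ a smooth representation of $\PGL_2$. None of these has a tempered irreducible quotient, by second adjointness and Casselman's criterion.

Every irreducible quotient of $I_P(3/2,\Sigma)$ is thus critical. The other two modules have the cuspidal support of some $I_P(3/2,\sigma)$, since a Weyl conjugate of their inducing character of the torus takes the value $|\cdot|^3$ on the coroot of the highest root. So their quotients are critical too. Hence $\dim\Hom_G(\mathcal D(P_E),\pi)\le d_E(\pi)$.

Next let $i\in\mathcal I$, and write $E=F\times K$ with $K=F[t]/(t^2-a)$. Then $v(P_i)$ is a quotient of the space of functions on the quadric of $\OO_0\perp\langle a\rangle$. The group $G$ has two orbits on this quadric: the closed orbit $G/Q$ and the open orbit
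\[ \{x\in\OO_0:x^2=a\}=G/\SU_3^K. \]
The constituents $1$ and $J_P(3/2,{\rm st})$ of $C^\infty(G/Q)$ are critical \cite[Props.~3.1, 3.2]{GS}. So $\dim\Hom_G(v(P_i),\pi)\le s_K(\pi)$.

For supercuspidal $\pi$, the functor $\Hom_G(-,\pi)$ is exact, and all these inequalities are equalities.
\end{proof}

\section{\bf Whittaker and Shalika periods}\label{S:shalika}

The cocharacter defining $Q_4$ grades $J_0$, with pieces of dimensions $1,8,8,8,1$ in degrees $-2,\dots,2$. The center $Z_4$ of $U_4$ has dimension $7$, and $U_4/Z_4$ is the spin representation of $\Spin_7$. Let $\psi_S$ be a character of $U_4$ given by an anisotropic spinor, and let $G'\cong G_2$ be its stabilizer in $\Spin_7$. Extend $\psi_S$ to $S=G'U_4$, trivially on $G'$, and put
\[ f(\tau)=\dim\Hom_S(\tau,\psi_S). \]
By Lemma \ref{L:dual}, $f(\tau)=f(\tau^\vee)$.

\subsection{\bf Whittaker periods of $\Pi$.}

\begin{prop}\label{P:whit}
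We have $\Pi_{V,\psi_V}\cong\ind_S^H\psi_S$. The module $\Pi_{V,\psi_\beta}$ has a filtration with pieces $\ind_S^H1$, $\ind_{\Spin_7U_4}^H1$ and $\C$.
\end{prop}

\begin{proof}
Both characters restrict to the character $(1,0,0,0)$ of $N$. By \eqref{E:MS}, the corresponding twisted Jacquet module along $N$ is the space of compactly supported functions on
\[ \{y\in J:\ \tr\,y=\tr\,y^\#=N_J(y)=0\}. \]
The group $U_\alpha$ acts by $y\mapsto y+ty^\#$. It acts trivially on the closed set $y^\#=0$, which consists of the two $H$-orbits $\{0\}$ and $H/\Spin_7U_4$.

If $y^\#\ne0$, we may conjugate so that $y^\#=e$, a fixed basis vector of $J_0(2)$. The identity
\[ y^\#\times(y\times b)=N_J(y)b+\tr(y^\#b)\,y \]
shows that $y\in e\times J$. This space lies in degrees $\ge0$, and its part in degree $0$ is a line on which the trace is nonzero. So $y=y_1+te$ with $y_1\in J_0(1)$.

The equation $y^\#=e$ puts $y_1$ on a sphere $\Spin_7/G'$, and $u\in U_4$ acts by $t\mapsto t+\langle u,y_1\rangle$. Hence the $U_\alpha$-orbits with $y^\#\neq0$ are parametrized by $H/S$, and $S$ acts on the base orbit by the translations $\langle u,y_1\rangle$. Both assertions follow on taking (twisted) $U_\alpha$-coinvariants.
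\end{proof}

\subsection{\bf Shalika period of $\Pi$.}
Put $Q^1=[L,L]U$. Its quotient by the center of $U$ is the Jacobi group. Let $\rho_\psi$ be the Heisenberg--Weil representation of its double cover. Write $G'={\rm Aut}(\OO')$, and let $\widetilde{\SL}_2\times G'$ act on $C_c^\infty(\OO_0')$ by the Weil representation.

\begin{prop}\label{P:shal}
For a suitable $\psi$, there is an exact sequence of $G\times G'$-modules
\[ 0\to\ind_{Q^1}^G\big(\rho_\psi\otimes C_c^\infty(\OO'_0)\big)\to\Pi_{U_4,\psi_S}\to C_c^\infty(G)\to0, \]
where the last term is the regular representation.
\end{prop}

\begin{proof}
The cocharacter defining $Q_4$ defines a parabolic subgroup of $E_8$ of type $D_7$. Let $\mathcal U$ be its unipotent radical and $\mathcal Z$ the center of $\mathcal U$. Under $\Spin(\OO_0)\times\Spin(\OO_0')\subset\Spin_{14}$ we have
\[ \mathcal U/\mathcal Z=\OO\otimes\OO',\quad \mathcal Z=\OO_0\oplus\OO_0',\quad U_4/Z_4=1\otimes\OO',\quad Z_4=\OO_0', \]
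and $\psi_S$ is given by $1'\in\OO'$.

For $z\ne0$, the module $\Pi_{\mathcal Z,\psi_z}$ is zero unless $z$ is isotropic, in which case it is an irreducible representation of $\mathcal U$. To see this, conjugate so that $\psi_z$ is nontrivial on $Z$. The decomposition $56=12+32+12$ gives the model $\Pi_{Z,\psi}=C_c^\infty(F^{12})\otimes\omega$, where $\omega$ is the Heisenberg representation of the $32$-dimensional space. The group $\mathcal Z$ acts on the fiber over $x\in F^{12}$ by the isotropic vector $(1,x,-q(x))$. In particular, the radical of the commutator form acts on a fiber by a $\Spin_{12}$-invariant character, hence trivially.

The characters of $\mathcal Z$ trivial on $Z_4$ are the $z\in\OO_0$. The nonzero isotropic ones form the orbit $G/Q^1$. For such $z$, equivariance forces the commutator form to be a multiple of $\langle za,b\rangle\langle a',b'\rangle$. So the fiber is the Heisenberg representation of $W\otimes\OO'$, with $W=\OO/z\OO$. The perfect group $Q^1\times G'$ necessarily acts on it by the Weil representation.

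Here $W$ is a quotient of $\OO_0$, with pieces of dimensions $1,2,1$ for the grading defined by $Q$. The first piece is spanned by the image of $1$. The group $Q^1$ acts through the Jacobi group, which is the stabilizer of $1$ in $\Sp(W)$. In the mixed model attached to the line through $1$, the group $1\otimes\OO'$ acts by characters, and taking $\psi_S$-coinvariants is evaluation at $1'$. What remains is the Weil representation of $(1^\perp/1)\otimes\OO'$, on which $U$ acts through $(1^\perp/1)\otimes1'$. This is $\rho_\psi\otimes C_c^\infty(\OO_0')$, and we obtain the first term.

It remains to consider $z=0$. By minimality and \cite{MW,Va}, a nontrivial character $\xi$ of $\mathcal U/\mathcal Z$ occurs in $\Pi$ exactly when $\xi$ is a pure spinor, and then with multiplicity one. Regard $\xi$ as a linear map $\OO\to\OO'$. It extends $\psi_S$ when $\xi(1)=1'$. After rescaling, Clifford multiplication by $(x,x')\in\OO_0\oplus\OO_0'$ sends $\xi$ to the map
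\[ a\mapsto\xi(xa)-x'\xi(a). \]
If this map is zero, then $x'=\xi(x)$. So the annihilator of $\xi$ has dimension $7$, that is, $\xi$ is pure, if and only if $\xi$ is an isomorphism of algebras. Each of $G$ and $G'$ acts simply transitively on these isomorphisms. This gives the last term.
\end{proof}

\begin{cor}\label{C:shal}
Let $\pi\in\Irr(G)$. Then $\Theta(\pi)\ne0$. If $\pi$ is generic and not critical, then $\dim\Hom_S(\Theta(\pi),\psi_S)\le1$.
\end{cor}

\begin{proof}
The first assertion holds because $\pi$ is a quotient of $C_c^\infty(G)$. For the second, note that $C_c^\infty(G)_{G'}=\C$, so only the first term of Proposition \ref{P:shal} matters.

The groups $G'$ and ${\rm O}(\OO_0')$ have the same orbits on $\OO_0'$, and each orbit carries an invariant measure that converges on $\OO'_0$. By localization along the norm map, the two groups have the same invariant distributions. By Rallis's theorem \cite[Ch.~3, IV]{MVW}, $C_c^\infty(\OO_0')_{G'}$ is therefore the irreducible principal series $I_{\bar\psi}(5/2)$ of $\widetilde{\SL}_2$. So it suffices to bound the dimension of
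\[ \Hom_G\big(\ind_{Q^1}^G(I_{\bar\psi}(5/2)\otimes\rho_\psi),\pi\big). \]

The root exchange in the proof of \cite[Lemma 11.3]{GS}, taken at $s=-5/2$, identifies this space with $\Hom_{Z_M}((\pi^\vee)_{U,\psi_\alpha},\C)$. Here $Z_M$ is the center of $M$. The same proof gives an exact sequence
\[ 0\to C_c^\infty(Z_M)\to(\pi^\vee)_{U,\psi_\alpha}\to(\pi^\vee)_{V,\psi_\alpha}\to0 . \]
An invariant functional on the last term would give an embedding $\pi^\vee\subset I_P(-3/2,\sigma)$ with $\sigma\in\Irr(\PGL_2)$. Then $\pi$ would be critical. Hence the dimension is at most $1$.
\end{proof}

\section{\bf Howe Duality for $G_2\times F_4$}\label{S:howe}

In this section we prove Theorem \ref{T:1}. Put $m(\pi,\tau)=\dim\Hom_{G\times H}(\Pi,\pi\otimes\tau)$.

\subsection{\bf Ping-pong with periods.}
By \eqref{E:NE}, Proposition \ref{P:whit} and Frobenius reciprocity,
\begin{equation}\label{E:e}
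\dim\Hom_N(\Theta(\tau),\psi_E)=e_E(\tau),\qquad\dim\Hom_V(\Theta(\tau),\psi_V)=f(\tau).
\end{equation}
Therefore, for every $\tau\in\Irr(H)$,
\begin{equation}\label{E:ping}
\sum_\pi m(\pi,\tau)\,d_E(\pi)\le e_E(\tau),\qquad\sum_{\pi\text{ generic}}m(\pi,\tau)\le f(\tau).
\end{equation}
If $\pi$ is not critical, Corollaries \ref{C:R} and \ref{C:shal} give
\begin{equation}\label{E:pong}
\sum_\tau m(\pi,\tau)\,e_E(\tau)\le d_E(\pi)+b_E(\pi),\qquad\sum_\tau m(\pi,\tau)\,f(\tau)\le1,
\end{equation}
the second inequality being for generic $\pi$.

\begin{prop}\label{P:count}
Suppose $\pi$ is not critical. Then $\sum_\tau m(\pi,\tau)$ is finite, and it is at most $1$ if $\pi$ is not distinguished. Two inequivalent representations that are neither critical nor distinguished have no common irreducible quotient of their lifts.
\end{prop}

\begin{proof}
For generic $\pi$, \eqref{E:ping} and \eqref{E:pong} give $\sum_\tau m(\pi,\tau)^2\le1$. For nongeneric $\pi$, choose $E$ with $0<d_E(\pi)<\infty$. Then
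\[ \sum_\tau m(\pi,\tau)^2\le1+b_E(\pi)/d_E(\pi). \]

Now let $\tau$ be a common quotient for $\pi_1\not\cong\pi_2$. If both are generic, then $2\le f(\tau)\le1$. Otherwise, say $\pi_2$ is nongeneric, and choose $E$ with $d_E(\pi_1)\ne0$. Then
\[ d_E(\pi_1)+d_E(\pi_2)\le e_E(\tau)\le d_E(\pi_2)<\infty. \]
Both conclusions are absurd.
\end{proof}

\subsection{\bf Finiteness of $\Theta(\pi)$.}
Since $\Theta(\pi)\ne0$ by Corollary \ref{C:shal}, Theorem \ref{T:1} follows from Proposition \ref{P:count} and the next result.

\begin{prop}
For every $\pi\in\Irr(G)$, the module $\Theta(\pi)$ has finite length. It is semisimple if $\pi$ is supercuspidal.
\end{prop}

\begin{proof}
Suppose first that $\pi$ is supercuspidal. Then $\pi\otimes\Theta(\pi)$ is a direct summand of $\Pi$, so $\Theta(\pi)$ has an invariant inner product. Its completion is a direct integral of irreducible unitary representations. As $\Theta(\pi)$ has countable dimension, the decomposition is given almost everywhere by $H$-maps from $\Theta(\pi)$ to the smooth vectors of the fibers \cite{Be}. So maps to irreducible representations separate the vectors of $\Theta(\pi)$. By Proposition \ref{P:count}, $\Theta(\pi)$ embeds in a finite direct sum of irreducible representations.

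Suppose next that $\pi_N\ne0$, and let $\sigma$ be an irreducible quotient of $\pi_N$. Then $\Theta(\pi)$ is a quotient of $(\Pi_N\otimes\sigma^\vee)_M$. The two pieces in (A) contribute representations induced from finite length representations of $L_3$ and $L_4$. The piece $\Pi_{\mathcal N}$ contributes a module of finite length, by (B).

Finally, suppose that $\pi_N=0$ and $\pi_U\ne0$. Then $\pi$ is not critical, and $\pi_U$ is cuspidal, hence generic. So $\Theta(\pi)$ is a quotient of $\Pi_{V,\psi_\beta}$. By Proposition \ref{P:whit}, this module is built from $\C$ and the modules induced from the $L_4$-modules $C_c^\infty(L_4/G')$ and $C_c^\infty(\GL_1)$.

The variety $L_4/G'$ of anisotropic spinors is spherical and wavefront. So each Bernstein component of $C_c^\infty(L_4/G')$ is finitely generated, by \cite[Thm.~5.1.5]{SV} and \cite{AAG}. Parabolic induction preserves this property, so $\Theta(\pi)$ has it too.

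Every point in the support of a component of $\Theta(\pi)$ over the Bernstein center gives an irreducible quotient, by Nakayama's lemma. By Proposition \ref{P:count}, only finitely many components are nonzero, and each has finite support. Hence $\Theta(\pi)$ has finite length.
\end{proof}

\section{\bf The Failure of Howe Duality}

In this section we prove Theorem \ref{T:2}. Let $\pi$ be supercuspidal and distinguished. By Lemma \ref{L:nongen}, all $d_E(\pi)$ are finite. By Theorem \ref{T:1}(i) and Corollary \ref{C:R},
\begin{equation}\label{E:exact}
\Theta(\pi)=\bigoplus_\tau m(\pi,\tau)\,\tau,\qquad\sum_\tau m(\pi,\tau)\,e_E(\tau)=d_E(\pi)+b_E(\pi).
\end{equation}

\subsection{\bf Proof of part (i).}
Choose $E$ with $b_E(\pi)>0$. If $\Theta(\pi)=\tau$ is irreducible, then \eqref{E:e} and \eqref{E:exact} give
\[ \dim\Hom_N(\Theta(\tau),\psi_E)>d_E(\pi). \]
So the supercuspidal quotient $\pi$ of $\Theta(\tau)$ is a proper direct summand. \qed

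\subsection{\bf Two lemmas on Jacquet modules.}
Write $\Theta_7$ for the big theta lift from $G$ to $\PGSp_6$. If $\pi'$ is supercuspidal, then $\Theta_7(\pi')$ is unitarizable. So it is irreducible or zero, and it determines $\pi'$ when nonzero \cite[Thm.~1.2]{GS}.

\begin{lemma}\label{L:Q1}
If $\pi'\in\Irr(G)$ is supercuspidal, then $\Theta(\pi')_{U_1}\cong\Theta_7(\pi')\otimes|\nu|^3$.
\end{lemma}

\begin{proof}
(Compare \cite[\S5]{SW}.) Apply \eqref{E:MS} to the conjugate of $\mathcal P$ defined by the highest coroot of $H$. It suffices to show that functions on the set of $x\in\Omega$ trivial on $U_1$ have no cuspidal $G$-component.

Such an $x$ is a nonzero linear map from the symplectic space $F^6$ to $\OO_0$. The equation $y^\#=0$ and its $\Sp_6$-conjugates give $x(u)x(u')=0$ whenever $u\perp u'$. Thus the image of $x$ is isotropic, and $x$ has a nonzero kernel. Changing $u$ by a vector in the kernel, we see that $x(u)x(u')=0$ for generic $u'$, and hence always.

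So the image of $x$ is a line or a plane with zero multiplication. It is fixed pointwise by a conjugate of $U$ or of $N$, which proves the claim.
\end{proof}

\begin{lemma}\label{L:B2}
Suppose the cuspidal support of $\tau\in\Irr(H)$ lies on a Levi subgroup of type $B_2$. Then every irreducible subquotient of $\Theta(\tau)$ is supercuspidal or trivial.
\end{lemma}

\begin{proof}
Let $\pi'$ be irreducible and not supercuspidal, with $\pi'_{V,\psi_\alpha}=\pi'_{V,\psi_\beta}=0$. Then $[M,M]$ acts trivially on $\pi'_N$, and $[L,L]$ acts trivially on $\pi'_U$. So $\pi'_V\ne0$, and a functional on $\pi'_V$ is invariant under $G$. Hence $\pi'$ is trivial. It therefore suffices to show that $\tau$ is not a quotient of $\Pi_{V,\psi_\alpha}$ or of $\Pi_{V,\psi_\beta}$.

For $\psi_\alpha$, the two pieces in (A) have cuspidal support in semisimple rank at most $1$. The piece $\Pi_{\mathcal N}$ contributes $(\Pi_{E_7})_{U_\alpha,\psi}=C_c^\infty(H/\Spin_9)$, the functions on primitive idempotents of $J$. This is excluded by (B).

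For $\psi_\beta$, Proposition \ref{P:whit} reduces us to showing that $C_c^\infty(L_4/G')$ has no component supported on the Levi subgroup of type $B_2$. Under the corresponding subgroup $\Sp_4\ltimes F^5$ of $\Spin_7$, a spinor is a pair $(a,b)\in F^4\oplus F^4$, of norm $\langle a,b\rangle$. The radical $F^5$ consists of the traceless self-adjoint operators $u$, acting by $b\mapsto b+ua$. For $a\ne0$ the vectors $ua$ fill out $a^\perp$. So the Jacquet module is a space of functions of $(a,\langle a,b\rangle)\in(F^4\smallsetminus0)\times F^\times$. It has no cuspidal $\Sp_4$-component, since each $a$ is fixed by the unipotent radical of a proper parabolic subgroup.
\end{proof}

\subsection{\bf Proof of part (ii).}
Let $\sigma$ be the big theta lift of $\pi$ to $\widetilde{\SL}_2$, for the Weil representation on $C_c^\infty(\OO_0)$. As $\pi$ is supercuspidal, $\sigma$ is zero or irreducible supercuspidal, by \cite[Prop.~8.1, Thm.~9.1]{GG}; see the proof of \cite[Prop.~14.2]{GS}.

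The Whittaker coinvariants of the Weil representation are the spaces $C_c^\infty(G/\SU_3^K)$. So the $s_K(\pi)$ are the dimensions of the various spaces of Whittaker functionals on $\sigma$. Hence $\sigma\ne0$ and $s_K(\pi)\le1$ for all $K$.

By Waldspurger \cite{W}, the hypothesis $s_{F\times F}(\pi)=0$ is equivalent to the vanishing of the lift of $\sigma$ to the split $\SO_3$ in the Witt tower of $\OO_0$. The lift of $\sigma$ to $\SO_5$ is then nonzero, being in the stable range, and supercuspidal, being a first occurrence \cite[Ch.~3]{MVW}. By \cite[(14.3) and Prop.~13.6]{GS}, the Jacquet module of $\Theta_7(\pi)$ for the Levi subgroup ${\rm GSp}_4$ has a nonzero cuspidal quotient. In particular, $\Theta_7(\pi)$ is irreducible, with cuspidal support of type $B_2$.

By Lemma \ref{L:Q1},
\[ \Theta(\pi)=\tau\oplus\Theta', \]
where $\tau$ is irreducible, $\tau_{U_1}=\Theta_7(\pi)\otimes|\nu|^3$ and $\Theta'_{U_1}=0$. If $\pi'$ is supercuspidal and $m(\pi',\tau)\ne0$, the same lemma gives $\Theta_7(\pi')\cong\Theta_7(\pi)$, so $\pi'\cong\pi$. Thus the cuspidal part of $\Theta(\tau)$ is $\pi$.

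By Lemma \ref{L:B2}, the rest of $\Theta(\tau)$ has no $\psi_E$-coinvariants. So $e_E(\tau)=d_E(\pi)$ by \eqref{E:e}, and \eqref{E:exact} becomes
\[ \dim\Hom_{H_E}(\Theta',\C)=b_E(\pi)\le1\qquad\text{for all }E. \]
Taking $E$ with $b_E(\pi)=1$ shows that $\Theta'\ne0$. Now take $E$ with $d_E(\pi)\ne0$. By \eqref{E:ping}, every irreducible summand of $\Theta'$ has a nonzero $H_E$-invariant functional. Hence $\Theta'$ is irreducible. It is not isomorphic to $\tau$, since $\Theta'_{U_1}=0$.

It remains to exhibit such $\pi$. To each supercuspidal representation $\rho$ of $\PGL_2$, \cite[Lemma 15.4]{GS} attaches injectively a supercuspidal representation $\pi_\rho$ of $G$. Its lift $\sigma$ to $\widetilde{\SL}_2$ comes from the anisotropic $\SO_3$. By \cite{W}, $\sigma$ does not lift to the split $\SO_3$. So every $\pi_\rho$ is distinguished and has $s_{F\times F}(\pi_\rho)=0$. \qed

\section{\bf Theta Correspondence for $PD^\times\times G_2$}\label{S:D}

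We now prove Theorem \ref{T:3}, independently of the previous sections. Put $\Gamma=D^\times/F^\times$ and let $\tau\in\Irr(\Gamma)$. By \cite[Prop.~7.1]{GS}, it suffices to find a cubic subfield $E\subset D$ with $\tau^{E^\times}\ne0$.

Let $\varpi$ be a uniformizer of $F$, and let $q$ be the order of the residue field. The group $\Gamma$ acts by conjugation on $X_k=\mathcal O_D/\varpi^k\mathcal O_D$. Put
\[ \mu_k(\tau)=\dim\Hom_\Gamma(\tau,\C[X_k])=\int_\Gamma\overline{\tr\,\tau(g)}\ |X_k^g|\,dg . \]
The stabilizer of each point of $X_k$ contains some $E^\times$. So it is enough to show that $\mu_k(\tau)\ne0$ for some $k$, and this follows from the next formula.

\begin{prop}
There is a constant $A(\tau)$ such that, for all large $k$,
\[ \mu_k(\tau)=A(\tau)\,q^{3k}-\tfrac13\dim(\tau)\,q^k . \]
\end{prop}

\begin{proof}
First take $\tau=\chi$, an unramified character of order $3$. Then $\mu_k(\chi)$ counts the orbits whose stabilizer lies in $F^\times\mathcal O_D^\times$. A lift $x\in\mathcal O_D$ of a point in such an orbit commutes with no uniformizer of $D$. So $x$ is conjugate into the unramified cubic subfield $E_0$.

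Write $D=\bigoplus_{i=0}^2E_0\eta^i$, where $\eta$ is a uniformizer inducing a generator $\phi$ of ${\rm Gal}(E_0/F)$. For $x,y\in\mathcal O_{E_0}$ and $g=\sum a_i\eta^i$, we have
\[ gx-yg=\sum a_i(\phi^ix-y)\eta^i, \]
and the nonzero terms have distinct valuations. So $gxg^{-1}\equiv y$ modulo $\varpi^k$ implies $\phi^jx\equiv y$, where $j$ is the valuation of $g$. Conversely, $\eta^j$ conjugates $x$ to $\phi^jx$. Therefore $\mu_k(\chi)$ is the number of free Galois orbits on $\mathcal O_{E_0}/\varpi^k$, which is $(q^{3k}-q^k)/3$.

For general $\tau$, the function $\tr\,\tau-\dim(\tau)\chi$ is locally constant and vanishes near $1$. For $g\ne1$, the kernel of ${\rm Ad}(g)-1$ on $D$ is the cubic field $F(g)$. Let $\varpi^{a_1},\dots,\varpi^{a_6}$ be the nonzero elementary divisors of this operator on $\mathcal O_D$. Then
\[ |X_k^g|=q^{3k+\sum_i\min(a_i,k)}. \]
The sum $\sum a_i$ is the least valuation of a $6\times6$ minor. It is locally constant on $\Gamma\smallsetminus\{1\}$, hence bounded on the support of our function. So $\mu_k(\tau)-\dim(\tau)\mu_k(\chi)$ is a constant multiple of $q^{3k}$ for large $k$.
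\end{proof}

\begin{thebibliography}{MVW}

\bibitem[AAG]{AAG} A. Aizenbud, N. Avni and D. Gourevitch, {\em Spherical pairs over close local fields.} Comment. Math. Helv. 87 (2012).

\bibitem[BGS]{BGS} P. Baki\'c, W. T. Gan and G. Savin, {\em $\SL_3$ dual pairs.} arXiv:2610.30479.

\bibitem[Be]{Be} J. Bernstein, {\em On the support of Plancherel measure.} J. Geom. Phys. 5 (1988).

\bibitem[BZ]{BZ} J. Bernstein and A. Zelevinsky, {\em Representations of the group $\GL(n,F)$, where $F$ is a local non-archimedean field.} Russian Math. Surveys 31 (1976).

\bibitem[BW]{BW} A. Borel and N. Wallach, {\em Continuous cohomology, discrete subgroups, and representations of reductive groups.} 2nd ed., AMS, 2000.

\bibitem[GG]{GG} W. T. Gan and N. Gurevich, {\em Nontempered A-packets of $G_2$: liftings from $\widetilde{\SL}_2$.} Amer. J. Math. 128 (2006).

\bibitem[GS05]{GS05} W. T. Gan and G. Savin, {\em On minimal representations definitions and properties.} Represent. Theory 9 (2005).

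\bibitem[GS]{GS} W. T. Gan and G. Savin, {\em Howe duality and dichotomy for exceptional theta correspondences.} Invent. Math. 232 (2023); arXiv:2102.00372.

\bibitem[GRS]{GRS} D. Ginzburg, S. Rallis and D. Soudry, {\em A tower of theta correspondences for $G_2$.} Duke Math. J. 88 (1997).

\bibitem[GrS]{GrS} B. H. Gross and G. Savin, {\em Motives with Galois group of type $G_2$: an exceptional theta-correspondence.} Compositio Math. 114 (1998).

\bibitem[KS]{KS} E. Karasiewicz and G. Savin, {\em The dual pair ${\rm Aut}(C)\times F_4$ ($p$-adic case).} arXiv:2312.02853.

\bibitem[Lo]{Lo} H. Y. Loke, {\em Restrictions of quaternionic representations.} J. Funct. Anal. 172 (2000).

\bibitem[LT]{LT} S. Lonka and R. Tandon, {\em Zero weight space for tori inside a division algebra.} J. Ramanujan Math. Soc. 33 (2018).

\bibitem[MS]{MS} K. Magaard and G. Savin, {\em Exceptional $\Theta$-correspondences. I.} Compositio Math. 107 (1997).

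\bibitem[MVW]{MVW} C. M{\oe}glin, M.-F. Vign\'eras and J.-L. Waldspurger, {\em Correspondances de Howe sur un corps $p$-adique.} Lecture Notes in Math. 1291, 1987.

\bibitem[MW]{MW} C. M{\oe}glin and J.-L. Waldspurger, {\em Mod\`eles de Whittaker d\'eg\'en\'er\'es pour des groupes $p$-adiques.} Math. Z. 196 (1987).

\bibitem[SV]{SV} Y. Sakellaridis and A. Venkatesh, {\em Periods and harmonic analysis on spherical varieties.} Ast\'erisque 396 (2017).

\bibitem[SW]{SW} G. Savin and M. Woodbury, {\em Matching of Hecke operators for exceptional dual pair correspondences.} J. Number Theory 146 (2015).

\bibitem[T]{T} Y. Takanashi, {\em Endoscopic description of the local Langlands correspondence for $G_2$.} arXiv:2609.19439.

\bibitem[Va]{Va} S. Varma, {\em On a result of Moeglin and Waldspurger in residual characteristic 2.} Math. Z. 277 (2014).

\bibitem[W]{W} J.-L. Waldspurger, {\em Correspondances de Shimura et quaternions.} Forum Math. 3 (1991).

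\end{thebibliography}
\end{document}
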